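# Rectifiability of the singular set of mass-minimizing chains with discrete coefficients, and of least-energy partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a normed abelian group whose norm takes a closed discrete set of values, for instance any finite group. We prove that the interior singular set of a mass-minimizing $m$-dimensional $G$-chain in Euclidean space is $(m-1)$-rectifiable, in every codimension, and that its branch points form an $(m-2)$-rectifiable set. The same holds for locally minimizing configurations of immiscible fluids, without the strict triangle inequality on the surface tensions.

## 1. Results

Let $m\ge2$, $n\ge1$ and $d=m+n$. Let $(G,|\cdot|)$ be a normed abelian group such that

$$\{|g|:g\in G\}\cap[0,R]\quad\text{is finite for every }R.\tag{D}$$

Let $T$ be a flat $m$-chain of finite mass in $\mathbb R^d$ with coefficients in $G$ [F]. It is *minimizing* in an open set $U$ disjoint from $\operatorname{spt}\partial T$ if $\mathbf M(T)\le \mathbf M(T+\partial R)$ for all chains $R$ compactly supported in $U$.

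A point of $U\cap\operatorname{spt}T$ is *regular* if near it $T$ is a smooth submanifold with constant coefficient. The other points form $\operatorname{Sing}T$. We call $z_0\in\operatorname{Sing}T$ a *branch point* if, for some $m$-plane $\pi$ and some $\alpha>0$,
$$\operatorname{dist}(z,z_0+\pi)=O(|z-z_0|^{1+\alpha})\quad\text{on }\operatorname{spt}T.$$
A set is *$k$-rectifiable* if countably many Lipschitz images of $\mathbb R^k$ cover $\mathcal H^k$-almost all of it. For $k=0$ this means countable.

**Theorem A.** *If $G$ satisfies (D) and $T$ is minimizing in $U$, then $\operatorname{Sing}T$ is $(m-1)$-rectifiable, and the set of branch points is $(m-2)$-rectifiable.*

Both dimensions are sharp. Take a triple junction times $\mathbb R^{m-1}$ with $G=\mathbb Z_3$, and $\{z^2=w^3\}\times\mathbb R^{m-2}$ with $G=\mathbb Z$.

**Theorem B.** *Let $(\sigma_{ij})$ be any metric on a finite set. Let $(E_i)$ be a Caccioppoli partition of an open set $U\subset\mathbb R^{m+1}$ that minimizes $\sum_{i<j}\sigma_{ij}\mathcal H^m(\partial^*E_i\cap\partial^*E_j)$ under compactly supported changes. Outside a relatively closed $(m-1)$-rectifiable set, the interface is locally a smooth minimal hypersurface separating two phases. The branch points form an $(m-2)$-rectifiable set.*

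We do not treat volume constraints or curved ambient spaces.

### Previous results

* Under (D), the regular set is open and dense, by Allard [A] and De Pauw–Züst [DZ]. The latter obtain almost everywhere regularity when all nonzero elements have the same norm. White [W4] showed that $\varepsilon$-regularity holds at multiplicity $g$ exactly when $g$ satisfies a strong triangle inequality.
* For $G=\mathbb Z$, the singular set has dimension at most $m-2$ (Almgren; see [DS]) and is $(m-2)$-rectifiable [DSk, DMS1, KW].
* For $G=\mathbb Z_p$ with its standard norm, the dimension bound $m-1$ is due to De Lellis, Hirsch, Marchese and Stuvard [DHMS1, DHMS2]. Rectifiability, with a finer description than ours, is due to De Lellis, Minter and Skorobogatova [DMS2].
* A recent OpenAI preprint [O] proves $\dim\operatorname{Sing}\le m-1$ for stationary *integral* varifolds. This applies to $T$ when the values of the norm are commensurable. It does not give rectifiability or $\sigma$-finiteness of $\mathcal H^{m-1}$. For such varifolds, Naber and Valtorta [NV] proved rectifiability of the set of points with no planar tangent cone.
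* For partitions, the regularity theory of White [W1] and Leonardi [L] assumes strict triangle inequalities.

To my knowledge, even $\mathcal H^m(\operatorname{Sing})=0$ was open for general incommensurable norms or surface tensions. Both rectifiability statements are also new for general finite groups with integer-valued norms.

### Method

The key idea of [DHMS1] is to describe a minimizer mod $2Q$ near a multiplicity-$Q$ plane by maps into a new target: two copies of Almgren's space of $Q$-points, glued along the collapsed configurations. That target is exactly the space of $0$-chains of total coefficient $Q$ that have no cancellation. This description makes sense in every group. Section 2 develops it, and Section 3 uses it to prove a superlinear excess estimate. That estimate is the only use of minimality beyond stationarity.

Sections 4 and 5 construct a frequency with summable errors at every singular point, without a center manifold. Section 6 deduces rectifiability.

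We also borrow several other ideas: higher integrability of the excess [DS], the planar frequency [KW], the fitting of minimal graphs [BDF, O], and the passage from frequency pinching to rectifiability [NV, DMSV, DSk].

### Conventions

We scale the norm so that $|g|\ge1$ for $g\neq0$. Chains of finite mass are then rectifiable [W3], so we may assume that $G$ is countable. We use slicing, the constancy theorem and the deformation theorem [F, W2]. The last implies that a $k$-cycle $Z$, $k\geq1$, bounds a chain of mass at most $C\mathbf M(Z)^{1+1/k}$ lying within distance $C\mathbf M(Z)^{1/k}$ of $\operatorname{spt}Z$.

Balls in $\mathbb R^d$ are written $\mathbf B_r$, and other balls $B_r$. Planes are identified with orthogonal projections. Let $\mu$ be the mass measure of $T$ and $S=S(z)$ its tangent plane. Stationarity says that $\int\operatorname{div}_SX\,d\mu=0$ for $X\in C^1_c(U;\mathbb R^d)$. By monotonicity [A], at $z_0\in U\cap\operatorname{spt}\mu$ the density $\Theta$ is at least $1$, and locally
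$$cr^m\le\mu(\mathbf B_r(z_0))\le Cr^m,\qquad \int_{\mathbf B_r(z_0)}\frac{|S^\perp(z-z_0)|^2}{|z-z_0|^{m+2}}\,d\mu<\infty.\tag{1.1}$$
Constants may depend on $m,n,G$ and this mass bound. A parameter $\delta$ always lies in $(0,\frac1{10}]$, so $\delta^{-C}$ absorbs constants. A dot denotes $d/dt$, where $t=\log r$.

## 2. Special multivalued maps for a general group

Fix $g\ne0$ and put $Q=|g|$. Let $\mathcal Z_g$ be the set of finite $0$-chains $P=\sum g_i[\![y_i]\!]$ in $\mathbb R^n$ with $\sum g_i=g$. Give it the metric
$$\mathcal F(P,P')=\inf\{\mathbf M(R):\partial R=P-P'\}.$$
Define
$$\mathcal A_g=\{P\in\mathcal Z_g:\mathbf M(P)=Q\}.$$
For $G=\mathbb Z$ this is Almgren's space. For $G=\mathbb Z_{2Q}$ and $g=Q$ it is the space $\mathscr A_Q$ of [DHMS1], with an equivalent metric.

An element of $\mathcal A_g$ has at most $Q$ atoms, and the norm is additive on each subfamily of its coefficients. A Lipschitz map $\Phi:\mathbb R^n\to\mathbb R^n$ induces a map $\Phi_\#:\mathcal A_g\to\mathcal A_g$ with no larger Lipschitz constant.

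**Matching.** Let $P,P'\in\mathcal A_g$ with $\mathcal F(P,P')<t$. Join atoms of $P$ and $P'$ whenever their distance is at most $t$. The resulting classes have diameter at most $2Qt$. Slice a filling of mass less than $t$ by the distance to one class. Some slice at a level in $(0,t)$ has mass less than $1$, so it vanishes. Hence $P$ and $P'$ have the same total coefficient, and therefore the same mass, in each class.

In particular, the barycenter $Q^{-1}\sum|g_i|y_i$ and the diameter of the support are Lipschitz functions on $\mathcal A_g$.

**Lemma 2.1.** *For each $P_0\in\mathcal A_g$ there is $\Xi:\mathcal A_g\times[0,1]\to\mathcal A_g$ with $\Xi(P,0)=P$, $\Xi(P,1)=P_0$ and*
$$\mathcal F(\Xi(P,\theta),\Xi(P',\theta'))\le C\mathcal F(P,P')+C|\theta-\theta'|\,\mathcal F(P,P_0).$$
*An $L$-Lipschitz map from a closed subset of $\mathbb R^m$ to $\mathcal A_g$ has a $CL$-Lipschitz extension to $\mathbb R^m$.*

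*Proof.* Let $t$ be a power of $2$. By repeated merging, enclose the closed balls $B_{4Qt}(y)$, $y\in\operatorname{spt}P_0$, in balls of radius at most $Ct$ whose doubles are disjoint. Let $\Phi_t$ collapse each enclosing ball to its center, equal the identity outside the doubles, and interpolate radially in between.

Interpolate linearly between consecutive powers of $2$, and set $\Phi_0=\mathrm{id}$. Then $\operatorname{Lip}\Phi_t\le2$ and $|\Phi_t-\Phi_{t'}|\le C|t-t'|$. Also $\Phi_t$ is constant on each $B_{2Qt}(y)$. By matching, $\Phi_{t\#}P=\Phi_{t\#}P_0$ whenever $\mathcal F(P,P_0)<t$.

With $D=\mathcal F(P,P_0)$, let $\Xi(P,\theta)$ be $(\Phi_{4\theta D})_\#P$ for $\theta\le\frac12$ and $(\Phi_{4(1-\theta)D})_\#P_0$ for $\theta\ge\frac12$. This has the stated properties.

Coning with $\Xi$ extends $L$-Lipschitz maps on spheres to $CL$-Lipschitz maps on balls. For any metric target, this property implies the extension statement, by the Whitney cube construction [LS, Theorem 1.5]. ∎

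**Lemma 2.2.** *Let $\Omega\subset\mathbb R^m$ be open and $f:\Omega\to\mathcal A_g$ Lipschitz. Then $\Omega$ splits into countably many Borel sets on each of which $f=\sum g_i[\![f_i]\!]$, with fixed $g_i$ and nowhere equal Lipschitz maps $f_i$. The sum $\mathbf G_f$ of their graphs, with coefficients $g_i$, has no boundary in $\Omega\times\mathbb R^n$. The pointwise Lipschitz constant $|Df|$ is a.e. comparable to $\max_i|Df_i|$.*

*Proof.* Induct on $\lfloor Q\rfloor$. Let $\Delta(x)=\operatorname{diam}\operatorname{spt}f(x)$. On $\{\Delta=0\}$ the map has one atom, its barycenter. Near a point with $\Delta>0$, matching splits $f$ into two Lipschitz maps with total coefficients of norm at most $Q-1$. This gives the decomposition. Matching at density points of the pieces gives the last statement.

Let $\chi:\mathbb R\to[0,1]$ be Lipschitz, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Obtain $f_\epsilon(x)$ by contracting $f(x)$ toward its barycenter by the factor $\chi(\Delta(x)/\epsilon)$. These maps are uniformly Lipschitz. Locally, each has a single atom or splits as above, so $\partial\mathbf G_{f_\epsilon}=0$ by induction. Over a bounded set, the mass of $\mathbf G_f-\mathbf G_{f_\epsilon}$ is at most $C|\{0<\Delta<2\epsilon\}|$, which tends to $0$. ∎

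## 3. The excess over a minimal surface

Let $0\in\operatorname{spt}\mu$, and suppose that $\operatorname{spt}\mu\cap\mathbf B_3$ lies within a small distance $\eta_0$ of $\mathbb R^m$. We work in $\mathbf B_3$. A *reference surface* is the graph $M$ of a smooth $\varphi:\mathbb R^m\to\mathbb R^n$ with $\|\varphi\|_{C^7(B_4)}\le\eta_0$. We use this notation:

* $\kappa=\max_{2\le i\le7}\sup_{B_4}|D^i\varphi|$;
* $p=p(z)$ is the nearest point of $M$, and $y=z-p$;
* $\Pi=T_pM$, $\Gamma=\Pi-S$, and $\tau^2=\operatorname{tr}(S\Pi^\perp)=\frac12|\Gamma|^2$;
* $\rho$ is the geodesic distance in $M$ from $(0,\varphi(0))$ to $p$;
* $A$ is the second fundamental form of $M$, and $A_y$ is the shape operator in direction $y$.

We have $Dp=(I-A_y)^{-1}\Pi$. Hence the Jacobian of $p$ on $S$ is
$$J=\det(I-A_y)^{-1}\det(\Pi S|_\Pi)^{1/2}.$$
Where $M$ is minimal, $\operatorname{tr}A_y=0$, and so
$$\operatorname{div}_Sy=\tau^2+O(\kappa^2|y|^2+\kappa|y|\tau^2),\tag{3.1}$$
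$$1-J=\tfrac12\tau^2+O(\kappa^2|y|^2+\tau^4),\qquad 1-J\ge c\tau^2-C|y|^2.\tag{3.2}$$

Since $y=\nabla\frac12|y|^2$, (3.1) makes $|y|^2$ a subsolution on the varifold. The usual mean value and Caccioppoli inequalities give
$$\sup_{\operatorname{spt}\mu\cap\mathbf B_\delta(z)}|y|^2+\delta^{2-m}\int_{\mathbf B_\delta(z)}\tau^2\,d\mu\le C\delta^{-m}\int_{\mathbf B_{2\delta}(z)}|y|^2\,d\mu.\tag{3.3}$$
For affine planes, (3.3) needs no smallness assumption. In particular, two affine planes within $L^2(\mu\llcorner\mathbf B_{1/2})$-distance $h$ of the support have directions differing by at most $Ch$.

Let $T_x$ be the slice of $T$ by $p$ at $x\in M$.

**Proposition 3.1.** *There are $\gamma\in(0,1]$ and $C$ with the following property. Let $r\in[\frac12,2]$. Suppose that $M$ is minimal on $\{\rho<r\}$, and that $|y|\le s\le\delta^C$ on $\operatorname{spt}\mu\cap\{\rho<r\}$. Then $p_\#T=g[\![M]\!]$ there for some $g\ne0$. With $Q=|g|$,*
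$$\int_{\rho<r-\delta}\tau^4\,d\mu+\int_{M\cap\{\rho<r-\delta\}}(\mathbf M(T_x)-Q)\le\delta^{-C}s^{2+\gamma}.\tag{3.4}$$
*Consequently, if $f$ is a function on $M$ supported in $\{\rho\le r-\delta\}$ and $|f|\le1$, then*
$$\int f(p)\,d\mu=Q\int_Mf+\frac12\int f\tau^2\,d\mu+O\Big(\kappa^2\int|f||y|^2\,d\mu+\delta^{-C}s^{2+\gamma}\Big).\tag{3.5}$$

*Proof.* The constancy theorem gives $g$. Formula (3.5) follows from (3.4), (3.2) and the area formula
$$\int_{p^{-1}(F)}J\,d\mu=\int_F\mathbf M(T_x).$$

*Step 0: a first comparison.* Over a disc $F$ with a good boundary slice, replace $T$ by $g[\![F]\!]$ plus the vertical wall joining that slice to its projection. Minimality gives
$$\mu(p^{-1}F)\le Q\operatorname{vol}F+Cs.$$
By (1.1), $g\neq0$.

Cover by discs of radius $c\delta$ and rescale. It then suffices to prove (3.4), with right side $Cs^{2+\gamma}$, on a disc of some fixed small radius. Use graph coordinates on $M$ and an orthonormal normal frame to identify the tube with $B_2\times\overline{B^n_s}$. Along $S$, the fiber coordinate has derivative $O(\tau+s)$.

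Define a measure on $B_1$, extended by zero, by
$$\mathbf e(F)=\int_{p^{-1}F}\tau^2\,d\mu+\int_F(\mathbf M(T_x)-Q)\,d\mathrm{vol}.$$
Let $\mathbf e^*$ be its centered maximal function, and $\mathsf d$ the density of its absolutely continuous part. By (3.2),
$$\mu(p^{-1}F)\le C(|F|+\mathbf e(F)),\qquad c\,\mathbf e(F)\le\mu(p^{-1}F)-Q\operatorname{vol}F+Cs^2|F|.\tag{3.6}$$
The first comparison therefore gives $\mathbf e(B_1)\le Cs$.

*Step 1: Lipschitz approximation.* We use the argument of Jerrard and Soner, as in [DS]. For a.e. segment $[x,x']$ parallel to an axis, the slice of $T$ over it has boundary $T_{x'}-T_x$. Project this slice to $\mathbb R^n$ and apply the coarea formula. It follows that, for every $P\in\mathcal Z_g$, the function $x\mapsto\mathcal F(T_x,P)$ is BV, with variation at most $Cp_\#((\tau+s)\mu)$.

Apply the maximal function estimate for BV functions to a countable dense set of $P$, and use (3.6). Off a null set, $x\mapsto T_x$ is then $C$-Lipschitz on $3B\cap\{\mathbf e^*\le\lambda_1\}$, whenever $20B\subset B_1$ and $\lambda_1\le1$.

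On this set $\mathbf M(T_x)\le Q+C\lambda_1$. By (D), we can fix $\lambda_1$ so small that this forces $T_x\in\mathcal A_g$.

*Step 2: the excess does not concentrate.* We claim that there are $c_0,\lambda_0>0$ with the following property. Let $s^2/c_0\le\lambda\le\lambda_0$. Let $B$ be a closed ball of radius $t$ with $20B\subset B_1$. Suppose that $\mathbf e(B)\ge\lambda|B|$, while $\mathbf e(B')\le\lambda|B'|$ for all larger concentric balls $B'$. Then
$$|3B\cap\{\mathsf d>c_0\lambda\}|\ge c_0|B|.\tag{3.7}$$

First, the weak $L^1$ inequality gives
$$|3B\cap\{\mathbf e^*>L\lambda\}|\le C|B|/L\qquad(L\ge4^m).\tag{3.8}$$
Choose a compact $K\subset3B\cap\{\mathbf e^*\le\lambda_1\}$ with $|3B\setminus K|\le C\lambda|B|$. Take it to avoid the null set of Step 1 and the null projection of the part of $T$ where $J=0$.

By Lemma 2.1, extend $T_x|_K$ to a $C$-Lipschitz map $f$ into $\mathcal A_g$, and retract its atoms onto $\overline{B^n_s}$. Then $\mathbf G_f=T$ over $K$. By (3.6), $T-\mathbf G_f$ has mass at most $C\lambda|B|$ over $3B$. Also $|Df|^2\le C(\mathsf d+s^2)$ a.e. on $K$.

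Suppose that (3.7) fails. Then
$$\int_{3B}|Df|^2\le C\lambda|B|,\qquad\int_{3B}|Df|\le C\sqrt{(c_0+\lambda)\lambda}\,|B|.$$
By the Poincaré inequality, some value $P_0$ of $f$ satisfies $\int_{3B}\mathcal F(f,P_0)\le Ct\int_{3B}|Df|$. Fix a small $\ell>0$. Interpolation between $W^{1,2}$ and $L^1$ gives
$$t^{-2}\int_{3B}\mathcal F(f,P_0)^2\le\big(\ell^3+C_\ell(c_0+\lambda)\big)\lambda|B|.$$
Since $f$ is $C$-Lipschitz, we also have $\mathcal F(f,P_0)\le\ell t$ on $3B$ when $\lambda_0$ is small.

Choose an annulus in $2B\setminus B$, of width $2\ell t$, on which $\int|Df|^2\le C\ell\lambda|B|$. In its outer half, choose a concentric sphere $\partial B''$ over which the slice $Z$ of $T-\mathbf G_f$ has mass at most $C\lambda t^{m-1}/\ell$.

By Lemma 2.2, $Z$ is a cycle. Fill it by the isoperimetric inequality, and retract the filling onto the wall $\partial B''\times\overline{B^n_s}$. The result $R$ has mass at most $C(\lambda/\ell)^{m/(m-1)}|B|$.

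Let $\zeta$ decrease linearly from $1$ to $0$ across the inner half of the annulus. Let $\tilde f$ be $\Xi(f,\zeta)$, with its atoms retracted onto $\overline{B^n_s}$. It is $C$-Lipschitz, equals $f$ near $\partial B''$, and satisfies
$$\int_{B''}|D\tilde f|^2\le\big(C\ell+C_\ell(c_0+\lambda)\big)\lambda|B|.$$
By (3.2), its graph over $B''$ has mass at most $Q\operatorname{vol}B''+C\int_{B''}(|D\tilde f|^2+s^2)$.

This graph plus $R$ is a competitor for $T$ over $B''$. By (3.6),
$$\lambda\le\big(C\ell+C_\ell(c_0+\lambda)\big)\lambda+C(\lambda/\ell)^{m/(m-1)}.$$
This is false if first $\ell$, and then $c_0$ and $\lambda_0$, are chosen small. So (3.7) holds.

*Step 3: iteration.* Put $e_0=\mathbf e(B_1)+s^2$. Let $C_0e_0\le\lambda\le\lambda_0$, with $C_0$ large, and let $a\le\frac34$.

Each point of $B_a\cap\{\mathbf e^*>\lambda\}$ is the center of a largest closed ball $B$ with $\mathbf e(B)\ge\lambda|B|$. Its radius is at most $C(e_0/\lambda)^{1/m}$. Select such balls so that the $3B$ are disjoint and the $15B$ cover. For a fixed large $L$, (3.7) and (3.8) give
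$$\mathbf e\big(3B\cap\{c_0\lambda<\mathbf e^*\le L\lambda\}\big)\ge\tfrac12c_0^2\lambda|B|\ge c\,\mathbf e(15B).$$
Sum these inequalities and fill the hole. For a fixed $\vartheta<1$ and $a'=a+C(e_0/\lambda)^{1/m}$, we get
$$\mathbf e(B_a\cap\{\mathbf e^*>L\lambda\})\le\vartheta\,\mathbf e(B_{a'}\cap\{\mathbf e^*>c_0\lambda\}).$$
Iterate along levels in geometric progression. The increments of the radius total less than $\frac14$. Thus, for some $\gamma\in(0,1]$,
$$\mathbf e(B_{1/2}\cap\{\mathbf e^*>\lambda\})\le Ce_0(e_0/\lambda)^\gamma.$$

Take $\lambda=e_0^{1/2}$. On $\{\mathbf e^*\le\lambda\}$ the measure $\mathbf e$ is absolutely continuous. Over this set, $\mathbf M(T_x)=Q$ and $\tau^2\le C\lambda$ almost everywhere. So the left side of (3.4), taken over $B_{1/2}$, is at most $Ce_0^{1+\gamma/2}$.

With (3.3), this yields $\mathbf e(B_{1/2})\le Cs^2+Ce_0^{1+\gamma/2}$. Start from $e_0\le Cs$ and repeat on a bounded number of smaller discs. We reach $e_0\le Cs^2$, and one more application proves (3.4). ∎

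## 4. Slow points

Let $0\in\operatorname{Sing}T$. Put $\mu_r(F)=r^{-m}\mu(rF)$ and $w=(1-|z|^2)_+$, and define
$$E(r)=\min_\pi\int w^2|\pi^\perp z|^2\,d\mu_r,\qquad W(r)=\int w^3\,d\mu_r-\Theta(0)\int_{\mathbb R^m}w^3.$$
The minimum is over $m$-planes through $0$. Since $0$ is singular, $E>0$. We call $0$ *slow* if $\limsup_{r\to0}E(r)/r=\infty$, and *fast* otherwise.

Choose a minimizing plane $\pi$ measurably in $r$. Write $y=\pi^\perp z$ and $z^\perp=S^\perp z$, and set
$$a=-\frac1E\int w^2\,y\cdot z^\perp\,d\mu_r,\qquad\mathcal D^2=\frac1E\int w^2|z^\perp+ay|^2\,d\mu_r.$$

**Proposition 4.1.** *At a slow point, $E(8r)\le CE(r)$ for all small $r$. As $r\to0$, we have $a\to a_0\in[0,\frac12]$ and $\log E/\log r\to2a_0$. Moreover,*
$$\int_0(\mathcal D^2+a^2E)\,\frac{dr}r<\infty.$$

*Proof.* Stationarity for the field $fz$ gives $\frac d{dt}\int f\,d\mu_r=-\int z^\perp\cdot\nabla f\,d\mu_r$. Hence, for a.e. $r$,
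$$\dot W=6\int w^2|z^\perp|^2\,d\mu_r=6E(a^2+\mathcal D^2),\qquad\dot E/E=2a+R,\tag{4.1}$$
where $R=4E^{-1}\int w|y|^2|z^\perp|^2\,d\mu_r\ge0$. By (1.1), $W$ and $\dot W$ tend to $0$ with $r$. Put $k=W/(3E)\ge0$. Then
$$\dot k=2\mathcal D^2+2a(a-k)-kR.\tag{4.2}$$

Call a small radius *doubling* if $E(8r)<2^{m+10}E(r)$. At such a radius, (3.3) and the comparison of planes give $s^2+\int_{\mathbf B_2}\tau^2\,d\mu_r\le CE$, where $s$ is the supremum of $|y|$ on $\operatorname{spt}\mu_r\cap\mathbf B_3$. Thus $|a|\le C$ and $R\le C\dot W(2r)$. We claim that, with $\beta=\gamma/2$,
$$|a-k|\le C_1E^\beta.\tag{4.3}$$

This is trivial unless $E$ is small. In that case Proposition 3.1 applies to $M=\pi$. By (3.5), $Q$ is close to $\Theta(0)$, so (D) forces $Q=\Theta(0)$. We have
$$w(z)^3=w(\pi z)^3-3w(z)^2|y|^2+O(|y|^4).$$
Therefore (3.5) gives $W=\frac12\int w^3\tau^2\,d\mu_r-3E+O(E^{1+\beta})$. Stationarity for $w^3y$ gives $\int w^3\tau^2\,d\mu_r=6(1+a)E$. This proves (4.3).

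The error in (4.3) need not be integrable in $t$. To deal with this, put
$$\Psi=(k-2C_1E^\beta)_+,\qquad\alpha=\beta/(1+\beta).$$
We claim that at a.e. doubling radius
$$\frac d{dt}\big(\Psi+CW^\alpha+CW(2r)\big)\ge2\mathcal D^2.\tag{4.4}$$
If $W=0$, then $\mathcal D=0$ and the claim holds. Otherwise there are two cases.

* Where $\Psi>0$, we have $a\ge k/2$ and $W^\alpha\ge cE^\beta$. By (4.1)–(4.3), $\dot\Psi\ge2\mathcal D^2-CaE^\beta-CR$. On the other hand, $\frac d{dt}W^\alpha\ge2\alpha W^\alpha a^2/k\ge caE^\beta$.
* Where $\Psi=0$, we have $\dot\Psi=0$ a.e. and $E\ge cW^{1-\alpha}$. So $\mathcal D^2\le\dot W/E\le C\frac d{dt}W^\alpha$.

This proves (4.4).

At doubling radii, $|a-\Psi|$ is bounded both by $CE^\beta$ and by $(\dot W/E)^{1/2}+W/E$. Hence $|a-\Psi|\to0$ as $r\to0$ through doubling radii.

Since $0$ is slow, there are arbitrarily small $r_0$ with $E(r)/r\le E(r_0)/r_0$ on $[r_0,16r_0]$. As $r^{m+2}E(r)$ is nondecreasing, all radii in $[r_0,2r_0]$ are doubling. By (4.1), $a\le\frac12$ at one of them.

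Decrease $r$ from there. As long as the radii remain doubling, (4.4) gives $a\le\frac12+o(1)$, where $o(1)\to0$ with $r_0$. Hence $\dot E/E\le2$. For $r\le r_0$ this implies $E(8r)\le512E(r)$, so by continuity doubling never fails.

Now (4.4) shows that $\Psi$, and hence $a$, converges, and that $\mathcal D^2$ is integrable. The remaining claims follow from (4.1) and the definition of a slow point. ∎

## 5. Fast points

Let $M$ be a reference surface. In this section put $w=(1-\rho^2/r^2)_+$ and $\xi=\rho\nabla\rho$. Define
$$H=r^{-m-2}\int w^2|y|^2\,d\mu,\qquad D=\frac{r^{-m}}6\int w^3\tau^2\,d\mu,\qquad N=\frac DH,$$
$$\mathcal D^2=\frac{r^{-m-2}}H\int w^2|\Gamma\xi+Ny|^2\,d\mu.$$
Define also the height and the *misfit*:
$$s(M,r)=r^{-1}\sup_{\operatorname{spt}\mu\cap\{\rho<r\}}|y|,\qquad b(M,r)=r^{-m-2}\sup_\psi\Big|\int\psi\cdot y\,d\mu\Big|.$$
Here $\psi$ ranges over the $1$-Lipschitz vector fields that vanish where $\rho\ge r$. All these quantities are scale invariant. At small radii, reference surfaces, $\kappa$ and the norms of $\varphi$ are understood after rescaling to unit size.

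**Lemma 5.1.** *Assume the hypotheses of Proposition 3.1. At radii in $[\frac14,r-\delta]$ where $H>0$, put $\theta=\kappa^2+\delta^{-C}s^{2+\gamma}/H$. Then*
$$\dot H/H=2(N-1)+O(\theta),\qquad\dot N=2\mathcal D^2+O(\theta(N+1)).$$

*Proof.* Let $Y$ be a tangent field on $M$, and put $X=(I-A_y)Y(p)$. For a vector $v$, write $e=Dp\,v$ and $\nu=\Pi^\perp v$. Then
$$D_vX=(I-A_y)\nabla_eY-(\nabla_eA)_yY-A_\nu Y+A(e,X).$$
Take the trace over $S$. In the second term, use the Codazzi equation and $\operatorname{tr}\nabla_YA=0$. The last two terms cancel up to $O(\kappa^2|Y||y|\tau)$, by the symmetry of $A$. Thus
$$\operatorname{div}_SX=\operatorname{div}_MY-\operatorname{tr}(\Gamma\nabla Y)+O\big(\kappa^2|Y||y|(|y|+\tau)+\|Y\|_{C^1}|y|\tau^2\big).\tag{5.1}$$

Normalize the radius to $1$. Then $\nabla w^k=-2kw^{k-1}\xi$ and $\nabla\xi=I+O(\kappa^2)$. Put
$$I_1=-\int w^2\,y\cdot\Gamma\xi\,d\mu,\qquad I_2=\int w^2|\Gamma\xi|^2\,d\mu.$$
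Test stationarity with three fields:

* $w^3y$;
* $|y|^2X$, with $Y=w^2\xi$;
* $X$, with $Y=w^3\xi$.

Use (3.1), (3.3) and (5.1). For the third field, also apply (3.5) to $\operatorname{div}_MY$, whose integral over $M$ vanishes. We obtain
$$D=I_1+O(\theta H),$$
$$4\int w\rho^2|y|^2\,d\mu=mH+2I_1+O(\theta H),$$
$$\int w^2\rho^2\tau^2\,d\mu=(m-2)D+2I_2+O(\theta(D+H)).$$
The last two left sides equal $\dot H+(m+2)H$ and $\dot D+mD$. This gives the first claim, together with
$$\dot N=2(I_2-NI_1)/H+O(\theta(N+1)).$$
Finally, $H\mathcal D^2=I_2-NI_1+N(D-I_1)$. ∎

**Lemma 5.2 (refitting).** *Assume the hypotheses of Proposition 3.1, with $C$ enlarged, and let $b=b(M,r)$. There is a graph $M'$, minimal on $\{\rho'<r-\delta\}$, such that $\varphi'-\varphi$ is supported in $B_r$ and*
$$\|\varphi'-\varphi\|_{C^7}\le\delta^{-C}(sb+s^3)^{1/2},\qquad b(M',r-\delta)\le\delta^{-C}s^2.$$

Note that $b\le Cs$ always. Also, changing $M$ to $M'$ changes $y$, $\Pi$ and $\rho$ by at most $C\|\varphi'-\varphi\|_{C^2}$.

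*Proof.* We shrink the disc $\{\rho<r\}$ a bounded number of times, each time by a small multiple of $\delta$.

Let $L$ be the Jacobi operator of $M$, so that $y\cdot L\psi=y\cdot\Delta^\perp\psi+\operatorname{tr}(A_yA_\psi)$. Let $\psi$ be a compactly supported normal field, and $(e_i)$ an orthonormal tangent frame. The field
$$X=\sum_i(y\cdot\nabla^\perp_{e_i}\psi)e_i-\psi(p)$$
satisfies $\operatorname{div}_SX=y\cdot L\psi+O(\|\psi\|_{C^2}(|y|^2+\tau^2))$, because the terms linear in $\Gamma$ cancel. Hence
$$\Big|\int y\cdot L\psi\,d\mu\Big|\le\delta^{-C}s^2\|\psi\|_{C^2}.$$

Let $\mathsf G$ be the Dirichlet inverse of $L$ on the disc, which exists since $\eta_0$ is small. Let $\chi$ be a cutoff equal to $1$ on a $c\delta$-neighborhood of a smaller disc $\Omega$. For a normal field $f$ supported in $\Omega$, take $\psi=\chi\mathsf Gf$. Then $L\psi=f+[L,\chi]\mathsf Gf$.

By interior estimates, the functional $f\mapsto-\int y\cdot[L,\chi]\mathsf Gf\,d\mu$ has norm at most $\delta^{-C}s$ on $L^2(\Omega)$. It vanishes on $LC_c^\infty(\Omega)$. So it is represented by $Qv$, where $v$ is a Jacobi field on $\Omega$, and
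$$\int y\cdot f(p)\,d\mu=Q\int_Mv\cdot f+O(\delta^{-C}s^2\operatorname{Lip}f).\tag{5.2}$$
On a smaller disc, $\|v\|_{C^1}\le\delta^{-C}s$. Taking $f=\zeta^2v$ for a cutoff $\zeta$ gives $\|\zeta v\|_{L^2}^2\le\delta^{-C}(sb+s^3)$.

Write $v=\Pi^\perp(0,\tilde v)$. Then $\tilde v$ solves the minimal surface system linearized at $\varphi$. On a smaller disc, Schauder estimates and the contraction principle give an exact solution $\varphi+\tilde v+v_2$ with $\|v_2\|_{C^{2,1/2}}\le C\|\tilde v\|^2_{C^{2,1/2}}$. Interior estimates for the difference of two solutions bound $\tilde v+v_2$ in $C^7$. Cutting off this difference defines $\varphi'-\varphi$ and proves the first estimate.

Where the cutoff equals $1$, the point $p+v(p)$ is within $\delta^{-C}s^2$ of $M'$, and the tangent planes differ by at most $\delta^{-C}s$. So $y'=y-v(p)+O(\delta^{-C}s^2)$.

Let $\psi$ be a test field for $b(M',r-\delta)$, and put $f=\Pi^\perp\psi|_M$. Then
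$$\int\psi\cdot y'\,d\mu=\int f(p)\cdot(y-v(p))\,d\mu+O(\delta^{-C}s^2).$$
By (5.2) and (3.5), this is $O(\delta^{-C}s^2)$. ∎

**Proposition 5.3.** *Let $0$ be a fast singular point. For every small $r$ there is a reference surface $M_r$, minimal on $\{\rho<r\}$, such that the quantities of $(M_r,r)$ satisfy*
$$0<H\le Cr^{1/2},\qquad\kappa\le Cr^{1/4},\qquad b\le CH^{3/4},$$
$$\lim_{r\to0}N\in[\tfrac54,\infty),\qquad\int_0\mathcal D^2\,\frac{dr}r<\infty.$$
*For $r'\in[r/2,r]$, the heights $H(r')$ and $H(r)$ are comparable, and the rescaled $C^2$ distance between $M_r$ and $M_{r'}$ is at most $CH^{11/20}$.*

*Proof.* Since $E(r)\le Cr$, (3.3) shows that the optimal planes converge to a plane $\pi=\mathbb R^m$. After a dilation,
$$|\pi^\perp z|\le\eta|z|^{3/2}\quad\text{on }\operatorname{spt}\mu\cap\mathbf B_{10},\tag{5.3}$$
with $\eta$ as small as we wish. Fix $\varepsilon\ll\gamma$, then $\varepsilon_1\ll\varepsilon$, both small in terms of the exponents $C$ above. Then choose $\eta$.

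Call $(M,r)$ *fitted* if $H>0$ is small and, with $\delta=H^\varepsilon$, the surface $M$ is minimal on $\{\rho<(1+\delta)r\}$ and
$$s(M,(1+\delta)r)\le H^{1/2-\gamma/20},\qquad b(M,(1+\delta)r)\le H^{3/4}.$$

*Step 1: there is a fitted pair with $4(N+1)\le H^{-\varepsilon}$.* Put $s_i=2^{1-i}\eta$ and $\delta_i=s_i^{\varepsilon_1}$. Let $R_0=1$ and $R_{i+1}=R_i-4\delta_i$. All the $R_i$ exceed $\frac34$.

Start with $M=\pi$. Suppose that $M$ is minimal, and $|y|\le s_i$ on the support, in $\{\rho<R_i\}$. Refit with $\delta_i$. If the new surface has $|y|\le s_{i+1}$ on the support in $\{\rho<R_{i+1}\}$, continue.

The corrections total at most $\sum\delta_i^{-C}s_i\le\eta^{1/2}$ in $C^7$. If the process never stopped, the limit would be a minimal surface containing the support near $0$. Then $0$ would be regular, by the constancy theorem.

So it stops at some $i$. Consider the last surface. At radius $R_i-\delta_i$ it has $s\le\delta_i^{-C}s_i$ and $b\le\delta_i^{-C}s_i^2$. At radius $r_0=R_i-2\delta_i$, the failed height test and (3.3) give
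$$\delta_i^Cs_i^2\le H\le\delta_i^{-C}s_i^2,\qquad D\le\delta_i^{-C}s_i^2.$$
Since $\varepsilon_1\ll\varepsilon$, this is the required pair $(M_0,r_0)$.

*Step 2: a fitted pair has $H\le6\eta r^{1/2}$.* Suppose not, and rescale to $r=1$. By (5.3), $|\pi^\perp z|\le H$ on the support. The map $p$ sends the support onto $M\cap\{\rho<1\}$, so $|\varphi|\le CH^{9/20}$ there. Interpolation with the $C^7$ bound gives $\|\varphi\|_{C^1}\le H^{1/3}$ there.

Since $\pi^\perp y=\pi^\perp z-(0,\varphi(\pi p))$, the misfit bound gives
$$H\le2\int w^2\,y\cdot\pi^\perp y\,d\mu\le CH^{3/2}+CH^{3/4+1/3}.$$
This is impossible for small $H$.

*Step 3: one step inward.* Let $(M_j,r_j)$ be fitted, with $N_j+1\le H_j^{-\varepsilon}$. Put $\delta=H_j^\varepsilon$ and $r_{j+1}=(1-5\delta)r_j$.

By Lemma 5.1 and a continuity argument, on $[r_{j+1},r_j]$ the height $H$ stays within a fixed factor of $H_j$, and
$$N+1\le2H_j^{-\varepsilon},\qquad\theta\le\kappa^2+H_j^{\gamma/4}.$$
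By (3.3), $s(M_j,(1-\delta)r_j)\le\delta^{-C}H_j^{1/2}$. Refit at that radius. The new surface $M_{j+1}$ is within $\delta^{-C}H_j^{5/8}\le H_j^{3/5}$ of $M_j$ in $C^7$. It is minimal up to radius $(1-2\delta)r_j$, where $s\le\delta^{-C}H_j^{1/2}$ and $b\le\delta^{-C}H_j$.

At radius $r_{j+1}$, the change of surface alters $\log H$ and $\log(N+1)$ by at most $CH_j^{1/10}$. Also $H_{j+1}^\varepsilon\le2\delta$. Hence $(M_{j+1},r_{j+1})$ satisfies the conditions for a fitted pair.

*Step 4: the process continues.* Suppose that the pairs up to index $k$ have been constructed. Put $M_r=M_j$ for $r\in(r_{j+1},r_j]$. Step $j$ has logarithmic length comparable to $H_j^\varepsilon$. So Step 2 gives
$$\sum_jH_j^{1/10}\le C\eta^{1/20},\qquad\kappa(r)\le C\eta^{1/2}r+C\sum_{r_j\ge r}\frac r{r_j}H_j^{3/5}\le C\eta^{1/2}r^{1/4}.$$
Likewise $|D\varphi|\le C\eta^{1/2}$. Also $|\varphi(0)|/r\le Cs$, because $0\in\operatorname{spt}\mu$. Thus all the surfaces remain reference surfaces.

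The sum of the jumps and the integral $\int\theta\,dt$ tend to $0$ with $\eta$, uniformly in $k$. Lemma 5.1 therefore gives
$$N(r')+1\le2(N(r)+1)\qquad(r'<r).$$
If $N_k\le10$, then $N_k+1\le H_k^{-\varepsilon}$ by Step 2. If $N_k>10$, then $N>4$ at all larger radii. So $H_k\le2H_0$, and $N_k+1\le\frac12H_0^{-\varepsilon}\le H_k^{-\varepsilon}$. In either case Step 3 applies again.

Since $N$ is bounded, $H$ is bounded below while $r$ stays away from $0$. Hence $r_j\to0$, and heights at comparable radii are comparable. At most $CH^{-\varepsilon}$ steps occur between $r$ and $r/2$, which gives the distance estimate.

Finally, $N$ is bounded and monotone up to summable errors. So it converges, and $\mathcal D^2$ is integrable. Moreover
$$2(\lim N-1)=\lim\frac{\log H}{\log r}\ge\frac12.\qquad∎$$

## 6. Proof of Theorem A

### Models at dyadic scales

Fix $z_0\in\operatorname{Sing}T$, and use the coordinates $2^j(z-z_0)$ with the rescaled measure. For all large $j$ we obtain a minimal surface $M$ and numbers $h>0$, $N_j$, $\epsilon_j$. They satisfy $\sum\epsilon_j^2<\infty$, $N_j\to N(z_0)\ge1$, and the following properties, where $C$ may depend on $z_0$.

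**(a)** $|y|\le Ch$ on $\operatorname{spt}\mu\cap\mathbf B_3$, and $\|y\|_{L^2(\mathbf B_{1/2})}\ge h/C$.

**(b)** $\|\Gamma z+N_jy\|_{L^2(\mathbf B_2)}\le\epsilon_jh$ and $\|S^\perp z\|_{L^2(\mathbf B_2)}\le\epsilon_j$.

**(c)** If $z_0$ is slow, then $M=\pi$ is a plane through $0$, $N(z_0)\le\frac32$, and $|N_j-1|h\le\epsilon_j$. The lower bound in (a) holds for the distance to every $m$-plane through $0$.

**(d)** If $z_0$ is fast, then $M$ tends to a plane $\pi$ in $C^3$ as $j\to\infty$, and $h^{1/4}\le\epsilon_j$. Also $|\int\psi\cdot y\,d\mu|\le Ch^{3/2}\operatorname{Lip}\psi$ for $\psi$ supported in $\mathbf B_3$.

To obtain these, choose $r\in[2^{2-j},2^{3-j}]$ at which the integrand in Proposition 4.1 or 5.3 is at most its mean over that interval. The second bound in (b) comes from (1.1).

At a slow point take the optimal plane, $h^2=E(r)$ and $N_j=1+a(r)$. Then $\Gamma z+N_jy=z^\perp+ay$, and the height bounds follow from doubling.

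At a fast point take $M=M_r$, $h^2=H(r)$ and $N_j=N(r)$. The upper bound in (a) is (3.3). The lower bound follows by comparing with $M_{r/32}$. For (b), use $|z-\xi|\le C(h+\kappa)$ and $\|\Gamma\|_{L^2(\mathbf B_2)}\le Ch$.

By the two propositions, $N(z_0)>1$ at every branch point.

From now on, norms are those of $L^2(\mu\llcorner\mathbf B_1)$. At a slow point let $\mathcal L$ be the space of $\mathbb R^d$-valued affine functions of $\pi z$. At a fast point let $\mathcal L=\{0\}$. Define a quadratic form on $\mathbb R^d\times\mathbb R$ by
$$q_j(v,\sigma)=\|S^\perp v\|^2+h^{-2}\operatorname{dist}(\Gamma v+\sigma y,\mathcal L)^2.$$

**Lemma 6.1.** *Let $k=m-1$ if $N(z_0)=1$, and $k=m-2$ otherwise. There is $c>0$ such that, for large $j$, the form $q_j$ has at most $k$ eigenvalues below $c$.*

*Proof.* Suppose not. Along a subsequence, there are $(k+1)$-dimensional spaces $\mathcal W_j\to\mathcal W$ on whose unit spheres $q_j\to0$. Write $N=N(z_0)$.

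*Case 1: $h$ is bounded away from $0$.* Then $z_0$ is slow, $N=1$ and $\dim\mathcal W=m$.

If $(0,1)\in\mathcal W$, then $\operatorname{dist}(y,\mathcal L)\to0$. So the support is $L^2$-close to an affine $m$-plane, which passes within $o(1)$ of $0$ by (3.3). Otherwise $\mathcal W$ projects onto an $m$-plane $\pi'\subset\mathbb R^d$ with $\|S-\pi'\|\to0$. Then (b) gives $\|\pi'^\perp z\|\to0$. Both conclusions contradict (c).

*Case 2: $h\to0$.* After rotations, $M\to\pi=\mathbb R^m$. By the constancy theorem for varifolds, $\mu$ tends to a positive multiple of Lebesgue measure on $\pi$.

Push $\mu$ forward by $(x,Y)=(\pi z,y/h)$ and pass to a weak limit. The variable $Y$ is bounded, by (a). Let $\bar y(x)$ and $\omega(x)$ be its conditional mean and variance over $x\in B_1$.

Let $Z=z$, or let $Z=v_j$ with $v_j\to v\in\pi$. Test stationarity with $f(x,Y)\Pi Z$, where $f$ is smooth and compactly supported in $x\in B_1$. We have $Dy=\Pi^\perp+o(h)$ and
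$$\Pi^\perp S\Pi Z=-\Gamma Z+O(\tau^2+\tau|\Pi^\perp Z|).$$
Since $\|\tau\|\le Ch$ and $\Pi^\perp Z\to0$, it follows that
$$\int\big(f\operatorname{div}_\pi Z+Z\cdot\nabla_xf-h^{-1}\Gamma Z\cdot\nabla_Yf\big)\,d\mu\to0.\tag{6.1}$$

Take $Z=z$, and let $f$ be $\zeta(x)Y_i$ or $\zeta(x)|Y|^2$. By (b), $\bar y$ is homogeneous of degree $N$, and $\omega$ is homogeneous of degree $2N$.

At a fast point, $\bar y=0$ by (d). At a slow point, testing with $\zeta e-(y\cdot e)\nabla\zeta$ for $e\perp\pi$ shows that $\bar y$ is harmonic. Since $1\le N\le\frac32$, it is linear, and it vanishes if $N>1$. In both cases $\omega\not\equiv0$: use (a) at a fast point, and apply (c) to the graph of $h\bar y$ at a slow point.

Now let $(v_j,\sigma_j)\in\mathcal W_j$ tend to $(v,\sigma)\in\mathcal W$. The first term of $q_j$ forces $v\in\pi$. Along a subsequence, the second gives $\|h^{-1}\Gamma v_j+\sigma Y-\ell\|\to0$ for some affine function $\ell(x)$. Then (6.1) yields
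$$\partial_v\bar y=\sigma\bar y-\ell,\qquad\partial_v\omega=2\sigma\omega.$$
The two sides of the second equation are homogeneous of different degrees. So $\sigma=0$ and $\partial_v\omega=0$.

If $\dim\mathcal W=m$, then $\omega$ is a nonzero constant that is homogeneous of positive degree. This is impossible.

It remains to treat $N>1$ and $\mathcal W=\{x_1=0\}\subset\pi$. Then $\omega=c_\pm|x_1|^{2N}$ on $\{\pm x_1>0\}$. Since $\bar y=0$, every $\ell$ above vanishes, so $\|\Gamma e_i\|=o(h)$ for $2\le i\le m$. By (b), $\|x_1\Gamma e_1+Ny\|=o(h)$.

We have $(1+o(1))\tau^2=\sum_{i\le m}|\Gamma e_i|^2$. Test with $\zeta y-\frac12|y|^2\nabla\zeta$, where $\zeta=\zeta(x)$ is supported off $\{x_1=0\}$. By (3.1),
$$\Delta\omega=2N^2\omega/x_1^2.$$
So $2N(2N-1)=2N^2$, and $N=1$. This is a contradiction. ∎

**Lemma 6.2.** *Let $z_0,z_1$ be both slow or both fast, and use primes for the data of $z_1$. Suppose that (a)–(d) hold at index $j$ for both points with a common $C$. Suppose also that $\epsilon_j$, $\epsilon_j'$ and the $C^3$ distances in (d) are small in terms of $C$. If $v=2^j(z_1-z_0)$ has $|v|<\frac14$, then*
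$$q_j(v,N_j-N_j')\le C'(\epsilon_j+\epsilon_j')^2.$$

*Proof.* Put $\epsilon=\epsilon_j+\epsilon'_j$. By (b), $\|S^\perp v\|\le\epsilon$.

*Slow points.* The plane $v+\pi$ is within $Ch$ of the support, so (c) gives $h'\le Ch$. By symmetry $h\le Ch'$, and hence $|\pi-\pi'|\le Ch$.

Write $a=N_j-1$ and $a'=N'_j-1$. Subtracting the two instances of (b) gives
$$\|S^\perp v+ay-a'y'\|\le C\epsilon h.$$
Modulo $\mathcal L$, we have $S^\perp v\equiv\Gamma v$ and $y'\equiv y+(\pi'^\perp-\pi^\perp)y$. The last term contributes at most $C|a'|h^2\le C\epsilon h$, by (c).

*Fast points.* Put $\bar h=\max(h,h')$. Both surfaces are close to the support, so both are graphs over $\pi$. Let $\phi=\varphi-\varphi'$.

By Proposition 3.1 for the plane, $\pi_\#\mu$ dominates Lebesgue measure. So (a) gives $|\phi|\le C\bar h$ on $B_{5/2}$. Elliptic estimates give $\|\phi\|_{C^2(B_2)}\le C\bar h$. Therefore
$$y'-y=\Pi^\perp(0,\phi(\pi z))+O(\bar h^2).$$
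Apply (d) at both points to $\psi=\zeta^2(0,\phi(\pi z))$, where $\zeta$ is a cutoff. This gives $\int\zeta^2|\phi|^2\,d\mu\le C\bar h^{5/2}$.

Elliptic estimates now give $|y-y'|+|\Pi-\Pi'|\le C\bar h^{5/4}$ on $\mathbf B_1$. The lower bounds in (a) then show that $h$ and $h'$ are comparable. Subtracting the two instances of (b) gives
$$\|\Gamma v+(N_j-N_j')y\|\le C\epsilon h+Ch^{5/4}\le C\epsilon h.\qquad∎$$

### A rectifiability criterion

We use two known results, valid for $1\le k<d$.

* **Azzam–Tolsa [AT, Theorem 1.1].** Let $\nu$ be a finite Borel measure with positive and finite upper $k$-density a.e. Put $\beta_\nu^2(z,r)=\inf_Lr^{-k-2}\int_{\mathbf B_r(z)}\operatorname{dist}(\cdot,L)^2\,d\nu$, the infimum being over affine $k$-planes. If $\int_0^1\beta_\nu^2(z,r)\,dr/r<\infty$ a.e., then $\nu$ is $k$-rectifiable.
* **De Lellis–Fleschler [DF].** A Souslin set is $k$-rectifiable if all its closed subsets of finite $\mathcal H^k$ measure are.

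**Lemma 6.3.** *Let $F\subset\mathbb R^d$ be bounded and $0\le k<d$. Suppose that each $z\in F$ has affine $k$-planes $L_j(z)\ni z$ and numbers $\epsilon_j(z)\geq0$, for $j\ge j_0$, such that $\sum_j\epsilon_j(z)^2\le\frac1{100}$ and*
$$\operatorname{dist}(z',L_j(z))\le2^{-j}(\epsilon_j(z)+\epsilon_j(z'))\quad\text{for all }z'\in F\text{ with }|z'-z|<2^{-j}.$$
*Then $F$ is $k$-rectifiable.*

*Proof.* If $k=0$, induction on $j$ shows that two points of $F$ at distance less than $2^{-j_0}$ coincide.

Let $k\ge1$. Take the closure of $\{(z,(\epsilon_j(z))_j):z\in F\}$ in $\mathbb R^d\times[0,1]^{\mathbb N}$. The hypotheses pass to this compact set, with limit planes. Choose the lexicographically least point in each fiber. We may thus assume that $F$ is compact and that the $\epsilon_j$ are Borel.

A closed subset of $F$ of finite $\mathcal H^k$ measure is, up to a null set, a countable union of Borel sets $F'$ for which $\nu=\mathcal H^k\llcorner F'$ satisfies $\nu(\mathbf B_r(z))\le Cr^k$. By the hypothesis and Fubini's theorem,
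$$\int\sum_j\beta_\nu^2(z,2^{-j})\,d\nu\le C\int\sum_j\epsilon_j^2\,d\nu<\infty.$$
Apply the two results above. ∎

### Conclusion

Consider either all of $\operatorname{Sing}T$ with $k=m-1$, or the branch points with $k=m-2$. Split the set into countably many bounded pieces, each consisting of points of one type, on which the constants in (a)–(d) and in Lemma 6.1 are uniform. Split again, so that on each piece Lemmas 6.1 and 6.2 apply for all $j\ge j_0$ and $\sum_{j\ge j_0}\epsilon_j^2$ is as small as we wish.

Let $z_0$ lie in such a piece. By Lemma 6.1, there is a $k$-dimensional subspace $\mathcal V_j\subset\mathbb R^d\times\mathbb R$ with $q_j\ge c\operatorname{dist}(\cdot,\mathcal V_j)^2$. Let $L$ be a $k$-plane containing the projection of $\mathcal V_j$ to $\mathbb R^d$. By Lemma 6.2, every $z_1$ in the piece with $|z_1-z_0|<2^{-j-2}$ satisfies
$$\operatorname{dist}(z_1,z_0+L)\le C2^{-j}\big(\epsilon_j(z_0)+\epsilon_j(z_1)\big).$$
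After shifting the index and multiplying the $\epsilon_j$ by a constant, Lemma 6.3 applies. This proves Theorem A. ∎

## 7. Proof of Theorem B

Following [W1], let $G$ be the group of integer vectors, indexed by the phases, whose entries sum to $0$. Let $|g|$ be the least total cost of writing $g$ as a sum of vectors $e_i-e_j$, each costing $\sigma_{ij}$. Then (D) holds, and the triangle inequality gives $|e_i-e_j|=\sigma_{ij}$.

A partition is a function $u$ with values in $X=\{e_i-e_1\}_i\subset G$. Its energy is the mass of the chain $T=\partial(u[\![\mathbb R^{m+1}]\!])$. This chain is stationary, but we know only that it minimizes among $X$-valued functions. So we must check that the competitors in Steps 0 and 2 of Proposition 3.1 come from partitions. No other competitors were used.

Here $n=1$. In the tube, $u$ equals a constant $u_-$ below the support. Call a $0$-chain in a fiber *admissible* if it is the chain of jumps of an $X$-valued step function starting from $u_-$. Almost all slices $T_x$ are admissible, and so is $g[\![0]\!]$.

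Push-forward by a nondecreasing map of $\mathbb R$ preserves admissibility. The maps $\Phi_t$ of Lemma 2.1 and the retraction onto $[-s,s]$ are nondecreasing. So Lemma 2.1 holds for the admissible part of $\mathcal A_g$, and we may take $f$ and $\tilde f$ to have admissible values.

Each of the two competitors differs from $T$ by a cycle supported in the closed tube over a disc. Hence it is the boundary of a $G$-valued function that equals $u$ outside that tube. Each consists there of a graph with admissible values and a chain in the lateral wall. So its slices over the open disc are admissible, and the function is $X$-valued almost everywhere.

Thus Proposition 3.1 holds for $T$, and Sections 4–6 apply unchanged. Near a regular point, $u$ is constant on each side of a smooth minimal hypersurface. ∎
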